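\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[bookmarks=false]{hyperref}

\numberwithin{equation}{section}

\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{claim}[thm]{Claim}

\newcommand{\C}{\mathbf{C}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ball}{\operatorname{Ball}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rL}{\mathord{\text{\rm L}}}
\newcommand{\rE}{\mathord{\text{\rm E}}}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\op}{^{\mathrm{op}}}

\begin{document}

\title[Irreducible inclusions of arbitrary factors]{Irreducible inclusions, relative commutants and pure couplings of arbitrary factors}
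\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which factors with separable predual embed irreducibly into a given factor $M$ of type ${\rm II_\infty}$ or ${\rm III}$ with separable predual: all those that are not of type ${\rm I}$. More generally, the relative commutant of the embedding can be any injective von Neumann algebra. We deduce this from the fact that every properly infinite injective von Neumann algebra is generated by commuting copies of any two factors that are not of type ${\rm I}$. We also show that any two normal states on such factors are the marginals of a pure state.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

An inclusion of factors $N \subset M$ is {\em irreducible} if $N' \cap M = \C 1$. When $M$ acts on a Hilbert space $H$, this means that the commuting factors $N$ and $M'$ generate $\B(H)$. In this form, the notion goes back to the {\em factorizations} of Murray--von Neumann \cite{MvN36}. In this paper, Hilbert spaces are separable, von Neumann algebras are nonzero and have separable predual, and embeddings are unital and normal. A factor is {\em diffuse} if it is not of type ${\rm I}$. We write $R$ for the hyperfinite type ${\rm II_1}$ factor.

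Most of the structure theory of infinite factors concerns subalgebras {\em with expectation}, that is, ranges of faithful normal conditional expectations. For instance, Houdayer--Isono \cite{HI17} obtain factoriality, Connes' type ${\rm III}$ invariants and fullness of amalgamated free products by locating the relative commutants of such subalgebras. An inclusion with expectation ties the two algebras closely. Semifiniteness \cite{To59} and injectivity pass to the subalgebra, and there are large families of type ${\rm II_1}$ factors none of which embeds into an amplification of another \cite{PV21}.

We ask what an irreducible inclusion says about the two factors when no expectation is assumed, and we answer this question completely when the ambient factor is infinite. The only property that the two factors must share is diffuseness. In particular, there is no relation between their types, their flows of weights or their $\tau$ invariants, and neither fullness nor injectivity passes in either direction.

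\subsection*{Irreducible inclusions and relative commutants}

Our first main result is the following embedding theorem.

\begin{letterthm}\label{thmA}
Let $M$ be any factor of type ${\rm II_\infty}$ or ${\rm III}$ and $N$ any diffuse factor.
\begin{itemize}
\item [$(\rm i)$] There are continuum many pairwise non unitarily conjugate embeddings $\rho : N \to M$ such that $\rho(N)' \cap M = \C 1$.
\item [$(\rm ii)$] For every injective von Neumann algebra $D$, there is an embedding $\rho : N \to M$ such that $\rho(N)' \cap M \cong D$.
\end{itemize}
These embeddings can be chosen so that there is no normal conditional expectation from $M$ onto $\rho(N)$, and no conditional expectation at all if $N$ is not injective.
\end{letterthm}

If $N \subset M$ is a type ${\rm I}$ subfactor, then $M \cong N \ovt (N' \cap M)$. Thus, a factor embeds irreducibly into $M$ if and only if it is diffuse. Item $(\rm ii)$ is sharp as well, since $N' \cap M$ is injective whenever $N$ and $M$ are injective.

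The closest earlier results require one of the two factors to be injective. Popa \cite{Po81} showed that every type ${\rm II_1}$ factor contains an irreducible copy of $R$, and Longo \cite{Lo87} constructed irreducible injective subfactors of infinite factors. More recently, Popa \cite{Po19} proved that $R$ embeds irreducibly into every diffuse factor and that every diffuse factor embeds irreducibly into $R \ovt \B(\ell^2)$. Irreducibility is not transitive, so such embeddings cannot simply be composed. As far as we know, Theorem \ref{thmA} is the first result that applies to every pair of factors.

To give some examples, every full diffuse factor, whatever its $\tau$ invariant, is an irreducible subfactor of every Powers factor. Every infinite amalgamated free product factor covered by \cite[Theorem A]{HI17} contains irreducible copies of all type ${\rm III_0}$ factors and of all property (T) type ${\rm II_1}$ factors. Taking $N = M$, we see that every infinite diffuse factor has continuum many irreducible sectors that are not automorphisms.

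\subsection*{Von Neumann algebras generated by commuting factors}

We derive Theorem \ref{thmA} from (the generic form of) a statement in which the two factors play symmetric roles.

\begin{letterthm}\label{thmB}
Let $N_1$ and $N_2$ be any diffuse factors and $P$ any properly infinite injective von Neumann algebra. Then there are embeddings $\rho_1 : N_1 \to P$ and $\rho_2 : N_2 \to P$ with commuting ranges such that
$$P = \rho_1(N_1) \vee \rho_2(N_2).$$
Moreover, $\rho_1$ and $\rho_2$ can be chosen to extend to a representation of $N_1 \otimes_{\min} N_2$.
\end{letterthm}

The class of algebras $P$ cannot be enlarged, since commuting copies of $R$ and $R \ovt \B(\ell^2)$ always generate a properly infinite injective algebra. Theorem \ref{thmB} is an analogue for correspondences of Mar\'echal's refinement \cite{Ma75} of Glimm's theorem \cite{Gl61}, according to which every separable ${\rm C}^*$-algebra that is not of type ${\rm I}$ has a representation generating $P$. The new difficulty is that the representation must be normal on $N_1$ and on $N_2$. Let us also compare with spatial tensor products. The tensor product of two full factors is full \cite{HMV16}, whereas commuting copies of two full type ${\rm II_1}$ factors can generate any injective type ${\rm III}$ factor.

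When $P = \B(H)$, we obtain the list of all the isomorphism types that occur in a factorization in the sense of \cite{MvN36}.

\begin{lettercor}\label{corC}
Let $N_1, \dots, N_n$ be any factors. They admit pairwise commuting normal representations on a Hilbert space $H$ that together generate $\B(H)$ if and only if the number of indices $i$ for which $N_i$ is diffuse is different from $1$.
\end{lettercor}

\subsection*{Pure states with prescribed marginals}

By the Schmidt decomposition, the two marginals of a normal pure state on $\B(H_1) \ovt \B(H_2)$ have the same nonzero eigenvalues. For diffuse factors, no constraint of this kind survives.

\begin{letterthm}\label{thmD}
Let $N_1$ and $N_2$ be any diffuse factors and $\psi_1 \in (N_1)_\ast$, $\psi_2 \in (N_2)_\ast$ any states. Then there is a pure state on $N_1 \otimes_{\min} N_2$ whose restrictions to $N_1$ and $N_2$ are $\psi_1$ and $\psi_2$.
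\end{letterthm}

For instance, $\psi_1$ may be a trace while $\psi_2$ is a faithful state with trivial centralizer.

Let us comment on the proofs. Since neither factor is assumed to be injective, we cannot build the embeddings from increasing sequences of matrix algebras. Instead, we perturb the coarse correspondence and apply the Baire category theorem, as is done for states in \cite{MV23}. The key step is Theorem \ref{thm-perturbation}. It moves a finite dimensional subspace of the coarse correspondence in such a way that $N_1$ and $N_2$ separately hardly notice the change, while $N_1 \ovt N_2$ approximately implements every contraction of the new subspace.

This rests on two arguments. Firstly, the Hahn--Banach theorem and excision \cite{AAP86} show that a normal state is close to an average of states whose supports compress a given finite set to prescribed scalars. This plays the role of Popa's local quantization \cite{Po81, Po19}, but we do not require the supports to be orthogonal. Secondly, we remove the cross terms caused by this lack of orthogonality by coupling the two factors on smaller and smaller projections. The way we then pass from the commutant back to $N_1 \ovt N_2$ is borrowed from the Knill--Laflamme criterion in quantum error correction \cite{KL97}.

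We stress that our inclusions have no expectation, so that they give no new criterion for the factoriality or the fullness of amalgamated free products. We also leave open the question of which pairs $(N, M)$ admit an embedding with no intermediate von Neumann subalgebra.

\tableofcontents

\section{Preliminaries}

\subsection*{Background on normal states}

Let $B \subset \B(H)$ be any von Neumann algebra. We write $\Ball(B)$ for its unit ball, $\mathcal U(B)$ for its unitary group and $\rL^2(B)$ for its standard form \cite{Ha75}. Every positive $\varphi \in B_\ast$ is implemented by a unique vector $\varphi^{1/2} \in \rL^2(B)^+$, and
\begin{equation}\label{eq-PS}
\|\varphi^{1/2} - \psi^{1/2}\|^2 \leq \|\varphi - \psi\|.
\end{equation}
For $\xi, \eta \in H$, we put $\omega_{\xi, \eta} = \langle \, \cdot \, \xi, \eta\rangle$ and $\omega_\xi = \omega_{\xi, \xi}$.

\begin{lem}\label{lem-transport}
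For all $\xi, \eta \in H$, there is $y \in \Ball(B')$ such that $\|y \xi - \eta\|^2 \leq \|(\omega_\xi - \omega_\eta)|_B\|$.
\end{lem}

\begin{proof}
Put $\varphi = \omega_\xi|_B$ and $\psi = \omega_\eta|_B$. There are $B$-modular partial isometries $v : H \to \rL^2(B)$ and $w : \rL^2(B) \to H$ such that $v\xi = \varphi^{1/2}$ and $w \psi^{1/2} = \eta$. Take $y = wv$ and use \eqref{eq-PS}.
\end{proof}

Every diffuse factor $N$ has a faithful normal state $\varphi$ with diffuse centralizer $N^\varphi$ (see \cite[Theorem 11.1]{HS90} and \cite[Lemma 2.1]{HU15}). Then $N^\varphi$ contains a copy of $\rL^\infty([0, 1])$ on which $\varphi$ is the Lebesgue integral. In particular, for every $m \geq 1$, it contains a partition of unity into $m$ projections of weight $1/m$. It also contains a {\em Haar unitary} $u$, meaning that $\varphi(u^m) = 0$ for every $m \neq 0$. Since the vectors $u^m \varphi^{1/2}$ are orthonormal and $\varphi^{1/2}$ is separating, we have $u^m \to 0$ $\sigma$-weakly as $|m| \to \infty$.

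\subsection*{Spaces of embeddings}

Let $N$ be any factor and $P \subset \B(H)$ any von Neumann algebra. We denote by $\Hom(N, P)$ the set of all embeddings $N \to P$. We give it the weakest topology for which the map $\rho \mapsto \omega \circ \rho \in N_\ast$ is norm continuous for every $\omega \in P_\ast$.

\begin{lem}\label{lem-polish}
The space $\Hom(N, P)$ is Polish and, for every $x \in N$, the map $\rho \mapsto \rho(x)$ is strongly continuous.
\end{lem}

\begin{proof}
If $\rho_n \to \rho$, then for all $x \in N$ and $\xi \in H$,
$$\|\rho_n(x)\xi - \rho(x)\xi\|^2 = \langle \rho_n(x^*x)\xi, \xi\rangle - 2 \operatorname{Re} \langle \rho_n(x)\xi, \rho(x)\xi\rangle + \|\rho(x)\xi\|^2 \to 0.$$
Choose norm dense sequences $(\omega_k)_k$ and $(\xi_l)_l$ in the unit balls of $P_\ast$ and $H$, and a $\sigma$-weakly dense sequence $(x_k)_k$ in $\Ball(N)$. The topology is then given by the metric
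$$d(\rho, \rho') = \sum_k 2^{-k} \|\omega_k \circ \rho - \omega_k \circ \rho'\| + \sum_{k, l} 2^{-k-l} \|\rho(x_k)\xi_l - \rho'(x_k)\xi_l\|.$$
It is separable since $\Hom(N, P)$ is homeomorphic to a subset of $(N_\ast)^{\N}$.

Let $(\rho_n)_n$ be a Cauchy sequence. The preadjoints of the maps $\rho_n$ converge pointwise in norm, so $\rho_n$ converges in the above sense to a normal unital positive map $\rho : N \to P$. Moreover $\rho_n(x_k) \to \rho(x_k)$ strongly, and hence $\rho(x_k^* x_l) = \rho(x_k)^* \rho(x_l)$ for all $k, l$. By normality, $\rho$ is multiplicative, and $d(\rho_n, \rho) \to 0$.
\end{proof}

\section{Perturbations of the coarse correspondence}\label{section-perturbation}

From now on, $N_1$ and $N_2$ are diffuse factors. For $i \in \{1, 2\}$, fix a faithful state $\varphi_i \in (N_i)_\ast$ with diffuse centralizer and a Haar unitary $u_i \in N_i^{\varphi_i}$. Put
$$\mathcal A = N_1 \ovt N_2, \qquad \mathcal A_0 = N_1 \odot N_2, \qquad K = \rL^2(N_1) \otimes \rL^2(N_2) \otimes \ell^2(\N),$$
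where $\odot$ is the algebraic tensor product. We equip $\mathcal A_0$ with the norm of $\mathcal A$, which is the minimal norm. We regard $N_1$ and $N_2$ as subalgebras of $\mathcal A$, and $\mathcal A$ as acting on the first two legs of $K$. The commutant $\mathcal A'$ is taken in $\B(K)$. Finally, we put $\varphi = \varphi_1 \otimes \varphi_2$ and $\Omega = \varphi_1^{1/2} \otimes \varphi_2^{1/2}$, and we write $(\delta_r)_{r \geq 0}$ for the canonical basis of $\ell^2(\N)$.

\subsection*{Averages of excising states}

\begin{lem}\label{lem-excision}
Let $N$ be any diffuse factor, $\psi \in N_\ast$ any state, $\mathcal F \subset N$ any finite subset and $\gamma > 0$. There is a nonzero projection $p \in N$ such that
\begin{equation}\label{eq-excision}
\forall x \in \mathcal F, \quad \|pxp - \psi(x)p\| < \gamma.
\end{equation}
\end{lem}

\begin{proof}
Regard $N$ as a ${\rm C}^*$-algebra. Since $N$ is a factor, any two nonzero closed ideals have a nonzero intersection. Every nonzero closed ideal contains a nonzero projection $q$. Since $qNq$ contains unital matrix algebras of all sizes, it has no nonzero finite dimensional representation. Hence $N$ is antiliminal. By \cite[11.2.4]{Di77}, these two properties imply that the pure states are weak$^*$ dense in the state space of $N$.

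Choose a pure state $\psi_0$ such that $|\psi_0(x) - \psi(x)| < \gamma/2$ for every $x \in \mathcal F$. Pure states can be excised \cite[Proposition 2.2]{AAP86}, so there is a positive element $a \in N$ of norm one such that $\|axa - \psi_0(x)a^2\| < \gamma/8$ for every $x \in \mathcal F$. Let $p = \mathbf 1_{[1/2, 1]}(a) \neq 0$ and let $b$ be the inverse of $ap$ in $pNp$. Then $\|b\| \leq 2$ and $pxp - \psi_0(x)p = b(axa - \psi_0(x)a^2)b$. This gives \eqref{eq-excision}.
\end{proof}

We say that a state $\alpha \in N_\ast$ is {\em $(\psi, \mathcal F, \gamma)$-excising} if its support $p$ satisfies \eqref{eq-excision} and $\alpha|_{pNp}$ has diffuse centralizer.

\begin{lem}\label{lem-average}
In the setting of Lemma \ref{lem-excision}, the state $\psi$ lies in the norm closed convex hull of the $(\psi, \mathcal F, \gamma)$-excising states.
\end{lem}

\begin{proof}
Otherwise, the Hahn--Banach theorem yields $h = h^* \in N$ and $\kappa > 0$ such that $\alpha(h) \leq \psi(h) - \kappa$ for every $(\psi, \mathcal F, \gamma)$-excising state $\alpha$. Apply Lemma \ref{lem-excision} to $\mathcal F \cup \{h\}$ and $\min(\gamma, \kappa)$ to obtain a projection $p$. Since $pNp$ is a diffuse factor, $p$ is the support of a $(\psi, \mathcal F, \gamma)$-excising state $\alpha$. Then $\alpha(h) = \alpha(php) > \psi(h) - \kappa$, which is absurd.
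\end{proof}

\subsection*{Couplings with small support}

\begin{lem}\label{lem-coupling}
Let $\alpha \in (N_1)_\ast$ and $\beta \in (N_2)_\ast$ be states with supports $p$ and $q$ such that $\alpha|_{pN_1p}$ and $\beta|_{qN_2q}$ have diffuse centralizers. There are projections $e_m \leq p \otimes q$ in $\mathcal A$ and states $\sigma_m \in \mathcal A_\ast$ such that
$$\sigma_m(e_m) = 1, \qquad \sigma_m|_{N_1} = \alpha, \qquad \sigma_m|_{N_2} = \beta$$
for every $m \geq 1$, and $e_m \to 0$ strongly.
\end{lem}

\begin{proof}
Write $p = \sum_{r = 1}^m p_r$ and $q = \sum_{r = 1}^m q_r$ with projections in the respective centralizers such that $\alpha(p_r) = \beta(q_r) = 1/m$. Put $e_m = \sum_r p_r \otimes q_r$ and $\sigma_m = m \, (\alpha \otimes \beta)(e_m \, \cdot \, e_m)$. Then
$$\sigma_m(x \otimes y) = m \sum_{r = 1}^m \alpha(p_r x p_r) \, \beta(q_r y q_r),$$
so that $\sigma_m$ is a state with marginals $\alpha$ and $\beta$. Since $\alpha \otimes \beta$ is faithful on $(p \otimes q)\mathcal A(p \otimes q)$ and $(\alpha \otimes \beta)(e_m) = 1/m$, we have $e_m \to 0$ strongly.
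\end{proof}

Lemmas \ref{lem-average} and \ref{lem-coupling} allow us to replace $\Omega$ by a vector on which $N_1$ and $N_2$ are strongly correlated.

\begin{prop}\label{prop-vector}
Let $\mathcal F_i \subset \Ball(N_i)$, $i \in \{1, 2\}$, be finite subsets and $\gamma > 0$. There are a unit vector $\Theta \in K$ and a state $\chi \in (\mathcal A')_\ast$ with the following properties.
\begin{itemize}
\item [$(\rm i)$] If $x \in \Ball(N_1)$, $y \in \Ball(N_2)$, and $x \in \mathcal F_1$ or $y \in \mathcal F_2$, then
$$|\langle (x \otimes y)\Theta, \Theta\rangle - \varphi(x \otimes y)| \leq 2\gamma.$$
\item [$(\rm ii)$] If $x \in \mathcal F_1$, $y \in \mathcal F_2$ and $T \in \Ball(\mathcal A')$, then
$$|\langle T(x \otimes y)\Theta, \Theta\rangle - \varphi(x \otimes y)\chi(T)| \leq 3\gamma.$$
\end{itemize}
\end{prop}

\begin{proof}
Apply Lemma \ref{lem-average} to $\varphi_1$ and to $\varphi_2$, and index both convex combinations by the product of their index sets. We obtain weights $\nu_1, \dots, \nu_J \geq 0$ of sum $1$, $(\varphi_1, \mathcal F_1, \gamma)$-excising states $\alpha_j$ with supports $p_j$, and $(\varphi_2, \mathcal F_2, \gamma)$-excising states $\beta_j$ with supports $q_j$, such that
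\begin{equation}\label{eq-average}
\Big\| \varphi_1 - \sum_{j = 1}^J \nu_j \alpha_j \Big\| < \gamma \quad \text{and} \quad \Big\| \varphi_2 - \sum_{j = 1}^J \nu_j \beta_j \Big\| < \gamma.
\end{equation}

Put $\mathcal X = \{x \otimes y : x \in \mathcal F_1, \ y \in \mathcal F_2\}$. By induction on $j \in \{1, \dots, J\}$, we choose a projection $f_j \leq p_j \otimes q_j$ in $\mathcal A$ and a unit vector $\Theta_j \in \rL^2(\mathcal A) \otimes \delta_j \subset K$ such that
$$f_j \Theta_j = \Theta_j, \qquad \omega_{\Theta_j}|_{N_1} = \alpha_j, \qquad \omega_{\Theta_j}|_{N_2} = \beta_j$$
and
\begin{equation}\label{eq-small}
\forall k < j, \ \forall X \in \mathcal X \cup \mathcal X^*, \quad \|f_j X \Theta_k\| \leq \gamma/J.
\end{equation}
Indeed, condition \eqref{eq-small} only involves finitely many vectors that have already been chosen. So it suffices to apply Lemma \ref{lem-coupling} to $(\alpha_j, \beta_j)$ and to take $f_j = e_m$ and $\Theta_j = \sigma_m^{1/2} \otimes \delta_j$ with $m$ large enough. Define
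$$\Theta = \sum_{j = 1}^J \nu_j^{1/2} \Theta_j \quad \text{and} \quad \chi = \sum_{j = 1}^J \nu_j \, \omega_{\Theta_j}|_{\mathcal A'}.$$

$(\rm i)$ The vectors $\Theta_j$ lie in pairwise orthogonal $\mathcal A$-invariant subspaces. Hence $\Theta$ is a unit vector and $\omega_\Theta = \sum_j \nu_j \omega_{\Theta_j}$ on $\mathcal A$. Let $x \in \Ball(N_1)$ and $y \in \mathcal F_2$. Since $(1 \otimes q_j)\Theta_j = \Theta_j$, we have
$$|\omega_{\Theta_j}(x \otimes y) - \alpha_j(x)\varphi_2(y)| = |\omega_{\Theta_j}(x \otimes (q_j y q_j - \varphi_2(y)q_j))| \leq \gamma.$$
Averaging over $j$ and using \eqref{eq-average} gives the estimate. The case $x \in \mathcal F_1$ is symmetric.

$(\rm ii)$ Let $X \in \mathcal X$ and $T \in \Ball(\mathcal A')$. The operator $T$ commutes with $X$ and with every $f_j$. Thus, for $k < j$, we have
$$\langle TX\Theta_k, \Theta_j\rangle = \langle T f_j X \Theta_k, \Theta_j\rangle \quad \text{and} \quad \langle TX\Theta_j, \Theta_k\rangle = \langle T\Theta_j, f_j X^* \Theta_k\rangle.$$
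By \eqref{eq-small}, both numbers have modulus at most $\gamma/J$. Since $(\sum_j \nu_j^{1/2})^2 \leq J$, it follows that
$$\Big| \langle TX\Theta, \Theta\rangle - \sum_{j = 1}^J \nu_j \langle TX\Theta_j, \Theta_j\rangle \Big| \leq \gamma.$$
Put $s_j = p_j \otimes q_j$. By \eqref{eq-excision}, we have $\|s_j X s_j - \varphi(X)s_j\| \leq 2\gamma$. Since $s_j\Theta_j = \Theta_j$ and $T$ commutes with $s_j$, we obtain
$$|\langle TX\Theta_j, \Theta_j\rangle - \varphi(X)\langle T\Theta_j, \Theta_j\rangle| \leq 2\gamma.$$
The last two inequalities yield $(\rm ii)$.
\end{proof}

\subsection*{Moving finite dimensional subspaces}

We first show that, as far as $N_1$ and $N_2$ can tell separately, every finite family of vectors comes from the cyclic subspace generated by $\Omega$.

\begin{lem}\label{lem-cyclic}
Let $\xi_1, \dots, \xi_n \in K$ and $\kappa > 0$. There are $Z_1, \dots, Z_n \in \mathcal A_0$ such that for all $a, b$ and every $i \in \{1, 2\}$,
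$$\|\omega_{\xi_a, \xi_b}|_{N_i} - \omega_{Z_a\Omega, Z_b\Omega}|_{N_i}\| < \kappa.$$
\end{lem}

\begin{proof}
By density, we may assume that $\xi_a = \sum_{r = 0}^S Z_{a, r}\Omega \otimes \delta_r$ with $Z_{a, r} \in \mathcal A_0$. Put $w = u_1 \otimes u_2 \in \mathcal A^\varphi$. Let $Z = x \otimes y$ and $Z' = x' \otimes y'$ be elementary tensors. For $t \in N_1$, we have
$$\langle t Z w^{mr}\Omega, Z' w^{ms}\Omega\rangle = \varphi_1(x'^* t x \, u_1^{m(r - s)}) \, \varphi_2(y'^* y \, u_2^{m(r - s)}).$$
If $r = s$, this equals $\langle tZ\Omega, Z'\Omega\rangle$. If $r \neq s$, the second factor tends to $0$ as $m \to \infty$, so the whole expression tends to $0$ uniformly for $t \in \Ball(N_1)$. The same holds for $t \in N_2$. Therefore $Z_a = \sum_{r = 0}^S Z_{a, r} w^{mr}$ works when $m$ is large enough.
\end{proof}

We can now prove the main technical result of the paper.

\begin{thm}\label{thm-perturbation}
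Let $\xi_1, \dots, \xi_n \in K$ be any orthonormal family and $\varepsilon > 0$. There is an orthonormal family $\eta_1, \dots, \eta_n \in K$ with the following properties.
\begin{itemize}
\item [$(\rm i)$] For all $a, b$ and every $i \in \{1, 2\}$, we have $\|(\omega_{\eta_a, \eta_b} - \omega_{\xi_a, \xi_b})|_{N_i}\| \leq \varepsilon$.
\item [$(\rm ii)$] For every contraction $X \in \mathbf M_n(\C)$, there is $Y \in \Ball(\mathcal A)$ such that $|\langle Y\eta_a, \eta_b\rangle - X_{ba}| \leq \varepsilon$ for all $a, b$.
\end{itemize}
\end{thm}

\begin{proof}
We write $\mathbf 1_{a = b}$ for the Kronecker symbol.

\begin{claim}\label{claim-scalar}
For every $\kappa > 0$, there are an orthonormal family $\eta_1, \dots, \eta_n \in K$ and a state $\chi \in (\mathcal A')_\ast$ such that for all $a, b, i$,
\begin{equation}\label{eq-claim}
\|(\omega_{\eta_a, \eta_b} - \omega_{\xi_a, \xi_b})|_{N_i}\| \leq \kappa \quad \text{and} \quad \|\omega_{\eta_a, \eta_b}|_{\mathcal A'} - \mathbf 1_{a = b}\,\chi\| \leq \kappa.
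\end{equation}
\end{claim}

\begin{proof}[Proof of Claim \ref{claim-scalar}]
Evaluating \eqref{eq-claim} at $1$ gives $|\langle \eta_a, \eta_b\rangle - \mathbf 1_{a = b}| \leq \kappa$. As $n$ is fixed, the Gram--Schmidt procedure moves such a family by an amount that tends to $0$ with $\kappa$. It is therefore enough to obtain \eqref{eq-claim} for every $\kappa$ without requiring orthonormality.

Take $Z_1, \dots, Z_n$ as in Lemma \ref{lem-cyclic} for $\kappa/2$. In particular $|\varphi(Z_b^* Z_a) - \mathbf 1_{a = b}| < \kappa/2$. Write $Z_a = \sum_{r = 1}^S x_{a, r} \otimes y_{a, r}$ with $x_{a, r} \in \Ball(N_1)$ and $y_{a, r} \in \Ball(N_2)$. Apply Proposition \ref{prop-vector} to
$$\mathcal F_1 = \{x_{b, s}^* x_{a, r}\}_{a, b, r, s}, \qquad \mathcal F_2 = \{y_{b, s}^* y_{a, r}\}_{a, b, r, s}, \qquad \gamma = \frac{\kappa}{6S^2},$$
and put $\eta_a = Z_a\Theta$.

For $t \in \Ball(N_1)$, we have $Z_b^* t Z_a = \sum_{r, s} x_{b, s}^* t x_{a, r} \otimes y_{b, s}^* y_{a, r}$. Hence Proposition \ref{prop-vector} $(\rm i)$ gives
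$$|\langle t\eta_a, \eta_b\rangle - \langle tZ_a\Omega, Z_b\Omega\rangle| \leq 2S^2\gamma \leq \kappa/2.$$
The same holds for $t \in \Ball(N_2)$, and the first inequality in \eqref{eq-claim} follows. For $T \in \Ball(\mathcal A')$, we have $\langle T\eta_a, \eta_b\rangle = \langle T Z_b^* Z_a\Theta, \Theta\rangle$. Hence Proposition \ref{prop-vector} $(\rm ii)$ gives
$$|\langle T\eta_a, \eta_b\rangle - \varphi(Z_b^* Z_a)\chi(T)| \leq 3S^2\gamma = \kappa/2,$$
and the second inequality follows.
\end{proof}

Apply the claim with $\kappa \leq \varepsilon$ such that $n^2(n + 1)\kappa \leq \varepsilon^2$. Then $(\rm i)$ holds. By convexity, it suffices to prove $(\rm ii)$ when $X$ is unitary. Put $\eta'_a = \sum_c X_{ca}\eta_c$. Since $X$ is unitary and $\sum_c |X_{ca}| \leq n^{1/2}$, the second inequality in \eqref{eq-claim} implies that
$$\|\omega_{\eta'_a, \eta'_b}|_{\mathcal A'} - \mathbf 1_{a = b}\,\chi\| \leq n\kappa.$$
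Consider the vectors $\eta = (\eta_a)_a$ and $\eta' = (\eta'_a)_a$ in $K \otimes \C^n$. The functionals that they induce on $\mathcal A' \otimes \mathbf M_n(\C)$ are at distance at most $n^2(n + 1)\kappa \leq \varepsilon^2$. The commutant of this algebra is $\mathcal A \otimes \C 1$. By Lemma \ref{lem-transport}, there is $Y \in \Ball(\mathcal A)$ such that $\sum_a \|Y\eta_a - \eta'_a\|^2 \leq \varepsilon^2$. Since $\langle \eta'_a, \eta_b\rangle = X_{ba}$, this proves $(\rm ii)$.
\end{proof}

\subsection*{Correcting the marginals}

The next lemma is only needed for Theorem \ref{thmD}.

\begin{lem}\label{lem-correction}
Let $\psi_i \in (N_i)_\ast$, $i \in \{1, 2\}$, be any states. Let $(\xi_n)_n$ be a sequence of unit vectors in $K$ such that $\|\omega_{\xi_n}|_{N_i} - \psi_i\| \to 0$ for $i \in \{1, 2\}$. Then there are unit vectors $\eta_n \in K$ such that $\|\eta_n - \xi_n\| \to 0$ and $\omega_{\eta_n}|_{N_i} = \psi_i$ for all $n$ and $i$.
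\end{lem}

\begin{proof}
Put $\theta_{i, n} = \psi_i + (\omega_{\xi_n}|_{N_i} - \psi_i)_+$. This functional dominates both $\psi_i$ and $\omega_{\xi_n}|_{N_i}$, and it converges to $\psi_i$ in norm. Since $\psi_i \leq \theta_{i, n}$, the map $\theta_{i, n}^{1/2}x \mapsto \psi_i^{1/2}x$, $x \in N_i$, extends to a right $N_i$-modular contraction of $\rL^2(N_i)$. So there is $c_{i, n} \in \Ball(N_i)$ such that $c_{i, n}\theta_{i, n}^{1/2} = \psi_i^{1/2}$. For every positive $x \in N_i$, we have
$$\langle x c_{i, n}\xi_n, c_{i, n}\xi_n\rangle \leq \theta_{i, n}(c_{i, n}^* x c_{i, n}) = \psi_i(x).$$
Moreover, by \eqref{eq-PS},
$$\|(1 - c_{i, n})\xi_n\| \leq \|(1 - c_{i, n})\theta_{i, n}^{1/2}\| = \|\theta_{i, n}^{1/2} - \psi_i^{1/2}\| \to 0.$$

Put $\xi'_n = (c_{1, n} \otimes c_{2, n})\xi_n$. Then $\|\xi'_n - \xi_n\| \to 0$. The functionals $\mu_{i, n} = \psi_i - \omega_{\xi'_n}|_{N_i}$ are positive and have the same norm $\kappa_n = 1 - \|\xi'_n\|^2$, which tends to $0$. Let $\zeta_n \in K$ implement $\kappa_n^{-1}\mu_{1, n} \otimes \mu_{2, n}$, with $\zeta_n = 0$ if $\kappa_n = 0$. Using the last leg of $K$, choose isometries $s_n, t_n \in \mathcal A'$ with orthogonal ranges such that $\|s_n\xi'_n - \xi'_n\| \leq 1/n$. Then $\eta_n = s_n\xi'_n + t_n\zeta_n$ has the required properties.
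\end{proof}

\section{Proofs of the main results}

\subsection*{Generic commuting pairs and proof of Theorem \ref{thmB}}

We use the notation of Section \ref{section-perturbation}. Let $P$ be any properly infinite injective von Neumann algebra. Write $P = \B(K) \ovt P_1$. The algebra $P_1$ is injective, so it is generated by an increasing sequence of finite dimensional unital subalgebras (see \cite{Co76} and \cite[Chapter XVI]{Ta03}). Define $\pi : \mathcal A \to P : Y \mapsto Y \otimes 1$.

For $v \in \mathcal U(P)$, put $\pi^v = \Ad(v^*) \circ \pi$ and identify $\pi^v$ with the pair $(\pi^v|_{N_1}, \pi^v|_{N_2})$. Let $\mathcal O = \{\pi^v : v \in \mathcal U(P)\}$ and let $\mathcal Y$ be the closure of $\mathcal O$ in $\Hom(N_1, P) \times \Hom(N_2, P)$. By Lemma \ref{lem-polish}, $\mathcal Y$ is a Polish space and every $\rho = (\rho_1, \rho_2) \in \mathcal Y$ is a pair with commuting ranges. We also write $\rho$ for the corresponding $\ast$-homomorphism $\mathcal A_0 \to P$. For every $Z \in \mathcal A_0$, the map $\rho \mapsto \rho(Z)$ is strongly continuous, and therefore
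\begin{equation}\label{eq-min}
\forall \rho \in \mathcal Y, \ \forall Z \in \mathcal A_0, \quad \|\rho(Z)\| \leq \|Z\|.
\end{equation}

For $\omega \in P_\ast$ and $\varepsilon > 0$, consider the open set
$$\mathcal V(\omega, \varepsilon) = \left\{ \rho \in \mathcal Y : |\omega(\rho(Z))| > \|\omega\| - \varepsilon \text{ for some } Z \in \Ball(\mathcal A_0) \right\}.$$
Fix a norm dense sequence $(\omega_k)_k$ in $P_\ast$ and put $\mathcal G = \bigcap_{k, m \geq 1} \mathcal V(\omega_k, 1/m)$. In view of \eqref{eq-min}, Theorem \ref{thmB} follows from the next result.

\begin{thm}\label{thm-generic}
Every set $\mathcal V(\omega, \varepsilon)$ is dense in $\mathcal Y$. Thus $\mathcal G$ is a dense $G_\delta$ subset of $\mathcal Y$. Moreover, $\rho_1(N_1) \vee \rho_2(N_2) = P$ for every $\rho \in \mathcal G$.
\end{thm}

\begin{proof}
Let $\rho \in \mathcal G$. By \eqref{eq-min}, we have $\|\omega_k \circ \rho\| = \|\omega_k\|$ for every $k$, where the first norm is computed on $\mathcal A_0$. By density, the map $\omega \mapsto \omega \circ \rho$ is isometric on $P_\ast$. Hence $\rho(\mathcal A_0)$ is $\sigma$-weakly dense in $P$.

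We now prove the density statement. Conjugation by $\mathcal U(P)$ permutes the sets $\mathcal V(\omega, \varepsilon)$ and $\mathcal O$ is dense in $\mathcal Y$. So it suffices to show that $\pi$ lies in the closure of each $\mathcal V(\omega, \varepsilon)$. This follows from the assertion below.

\begin{claim}\label{claim-density}
Let $\theta_0, \dots, \theta_m \in P_\ast$ have norm at most $1$ and let $\varepsilon > 0$. There is $v \in \mathcal U(P)$ such that $\pi^v \in \mathcal V(\theta_0, 3\varepsilon)$ and $\|(\theta_r \circ \pi^v - \theta_r \circ \pi)|_{N_i}\| \leq 3\varepsilon$ for all $r$ and $i$.
\end{claim}

To prove the claim, choose a nonzero finite rank projection $f_0 \in \B(K)$ such that $f = f_0 \otimes 1$ satisfies
\begin{equation}\label{eq-cut}
\forall r \in \{0, \dots, m\}, \quad \|\theta_r - \theta_r(f \, \cdot \, f)\| < \varepsilon.
\end{equation}
By Kaplansky's density theorem, there are a finite dimensional unital subalgebra $G \subset P_1$ and a contraction $X \in f_0\B(K)f_0 \otimes G$ such that
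\begin{equation}\label{eq-norming}
|\theta_0(X)| > \|\theta_0\| - \varepsilon.
\end{equation}
Write $G = \bigoplus_j \mathbf M_{d_j}(\C)$ and $K_j = K \otimes \C^{d_j}$, so that $\B(K) \otimes G = \bigoplus_j \B(K_j)$. This subalgebra of $P$ contains $\pi(\mathcal A)$, $f$ and $X$. Let $(c_a)_{a \in I_j}$ be an orthonormal basis of $f_0K \otimes \C^{d_j}$. Put $I = \bigsqcup_j I_j$ and $n = |I|$. In these bases, the elements of $f(\B(K) \otimes G)f$, and in particular $X$, are block diagonal $n \times n$ matrices.

Since the $\mathcal A$-module $K$ has infinite multiplicity, there are $\mathcal A$-modular unitaries $W : \bigoplus_j K_j \to K$ and $V_j : K \to K_j$. Apply Theorem \ref{thm-perturbation} to the orthonormal family $\xi_a = Wc_a$, $a \in I$, with $\varepsilon/n$ in place of $\varepsilon$. We obtain an orthonormal family $(\eta_a)_{a \in I}$. Choose unitaries $v_j \in \B(K_j)$ such that $v_jc_a = V_j\eta_a$ for every $a \in I_j$, and put $v = \bigoplus_j v_j \in \mathcal U(P)$.

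Let $Y \in \mathcal A$. For $a, b \in I_j$, the $(b, a)$ entries of the block diagonal matrices $f\pi(Y)f$ and $f\pi^v(Y)f$ are respectively
$$\langle Y\xi_a, \xi_b\rangle \quad \text{and} \quad \langle Y\eta_a, \eta_b\rangle.$$
An $n \times n$ matrix whose entries are bounded by $\varepsilon/n$ has norm at most $\varepsilon$. Thus Theorem \ref{thm-perturbation} $(\rm i)$ gives $\|f\pi^v(x)f - f\pi(x)f\| \leq \varepsilon$ for every $x \in \Ball(N_1) \cup \Ball(N_2)$. With \eqref{eq-cut}, this yields $\|(\theta_r \circ \pi^v - \theta_r \circ \pi)|_{N_i}\| \leq 3\varepsilon$.

Likewise, Theorem \ref{thm-perturbation} $(\rm ii)$ gives $Y \in \Ball(\mathcal A)$ such that $\|f\pi^v(Y)f - X\| \leq \varepsilon$. With \eqref{eq-cut} and \eqref{eq-norming}, this yields $|\theta_0(\pi^v(Y))| > \|\theta_0\| - 3\varepsilon$. Since $\pi^v$ is normal on $\mathcal A$, Kaplansky's density theorem allows us to replace $Y$ by an element of $\Ball(\mathcal A_0)$. This proves the claim. The Baire category theorem then shows that $\mathcal G$ is dense.
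\end{proof}

\subsection*{Proof of Theorem \ref{thmA}}

Put $N_1 = N$ and $N_2 = M\op$. Let $D$ be any injective von Neumann algebra. On $H = \rL^2(D) \otimes \ell^2(\N)$, the algebra $P = (D \otimes \C 1)'$ is injective and properly infinite, and $P' \cong D$. Let $\mathcal O$, $\mathcal Y$ and $\mathcal G$ be as above. Observe that every element of $\mathcal O$, viewed as a representation of $\mathcal A$ on $H$, is unitarily equivalent to $K$.

We impose two more generic conditions. Fix a dense sequence $(\zeta_k)_{k \geq 1}$ in the unit sphere of $H$ and put
\begin{align*}
\mathcal W_k &= \left\{ \rho \in \mathcal Y : \|\omega_\xi \circ \rho_2 - \varphi_2\| < 1/k \text{ for some unit vector } \xi \in H \right\}, \\
\mathcal W'_k &= \left\{ \rho \in \mathcal Y : \|\omega_{\rho_1(u_1^m)\zeta_k, \zeta_k} \circ \rho_2\| < 1/2 \text{ for some } m \geq 1 \right\}.
\end{align*}
These sets are open by Lemma \ref{lem-polish}. The vector $\Omega \otimes \delta_0 \in K$ shows that $\mathcal O \subset \mathcal W_k$. For every $\zeta \in K$, we have $\|\omega_{u_1^m\zeta, \zeta}|_{N_2}\| \to 0$. Indeed, this is clear when $\zeta$ is a finite sum of elementary tensors because $u_1^m \to 0$ weakly, and the general case follows by approximation. Hence $\mathcal O \subset \mathcal W'_k$. It follows that
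$$\mathcal G_0 = \mathcal G \cap \bigcap_{k \geq 1} (\mathcal W_k \cap \mathcal W'_k)$$
is a dense $G_\delta$ subset of $\mathcal Y$.

\begin{claim}\label{claim-standard}
For every $\rho \in \mathcal G_0$, the right $M$-module $(H, \rho_2)$ is isomorphic to $\rL^2(M)$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim-standard}]
Any two normal representations of a factor on separable Hilbert spaces with infinite commutants are unitarily equivalent. Since $M$ is infinite, we only have to check that the factor $\rho_2(N_2)'$ is infinite. This is automatic if $M$ is of type ${\rm III}$.

Suppose that $M$ is of type ${\rm II_\infty}$ and that $\rho_2(N_2)'$ is finite. Then $H$ has finite dimension $d$ over $(N_2, \Tr)$, and the support of every state $\omega_\xi \circ \rho_2$ has trace at most $d$. The set $\{y \in N_2 : 0 \leq y \leq 1, \ \Tr(y) \leq d\}$ is $\sigma$-weakly compact and does not contain $1$. Since $\varphi_2$ is faithful, its maximum $c$ on this set satisfies $c < 1$. Therefore $\|\omega_\xi \circ \rho_2 - \varphi_2\| \geq 1 - c$ for every unit vector $\xi \in H$. This is impossible since $\rho \in \bigcap_k \mathcal W_k$.
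\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
$(\rm ii)$ Let $\rho \in \mathcal G_0$. By Claim \ref{claim-standard}, we may identify $H$ with $\rL^2(M)$ and $\rho_2(N_2)'$ with $M$. Then $\rho_1 : N \to M$ is an embedding, and Theorem \ref{thm-generic} gives
$$\rho_1(N)' \cap M = (\rho_1(N_1) \vee \rho_2(N_2))' = P' \cong D.$$

$(\rm i)$ Take $D = \C$, so that $P = \B(H)$. Every $\rho \in \mathcal G_0$ then defines an irreducible representation of $N_1 \otimes_{\min} N_2$ and an irreducible embedding $N \to M$. If two such embeddings are unitarily conjugate in $M$, the two representations are unitarily equivalent.

Fix $\rho^0 \in \mathcal G_0$. Every $\rho \in \mathcal Y$ that is unitarily equivalent to $\rho^0$ belongs to one of the closed sets
$$\mathcal C_k = \left\{ \rho \in \mathcal Y : |\langle \rho(Z)\zeta_1, \zeta_1\rangle - \langle \rho^0(Z)\zeta_k, \zeta_k\rangle| \leq 1 \text{ for every } Z \in \Ball(\mathcal A_0) \right\}.$$
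If $\rho \in \mathcal O$, then $\rho$ is a factor representation that is not of type ${\rm I}$. So $\rho$ is disjoint from $\rho^0$, and the states $\omega_{\zeta_1} \circ \rho$ and $\omega_{\zeta_k} \circ \rho^0$ are at distance $2$. Thus $\mathcal C_k \cap \mathcal O = \emptyset$ and $\mathcal C_k$ is nowhere dense.

Unitary equivalence is therefore an analytic equivalence relation with meager classes on the Polish space $\mathcal G_0$. By the Kuratowski--Ulam theorem, it is meager in $\mathcal G_0 \times \mathcal G_0$. By Mycielski's theorem, $\mathcal G_0$ contains a Cantor set of pairwise inequivalent points (see \cite[Theorems 8.41 and 19.1]{Ke95}). This proves $(\rm i)$.

It remains to prove the assertions about conditional expectations, for every $D$ and every $\rho \in \mathcal G_0$. Suppose that $\rE : M \to \rho_1(N)$ is a normal conditional expectation. The normal state $\varphi_1 \circ \rho_1^{-1} \circ \rE$ is invariant under $\Ad(\rho_1(u_1))$. Let $\xi \in H = \rL^2(M)$ be a unit vector implementing it. For every $m$, Lemma \ref{lem-transport} provides $y_m \in \Ball(N_2)$ such that $\rho_2(y_m)\rho_1(u_1^m)\xi = \xi$. Choose $k$ with $\|\zeta_k - \xi\| < 1/4$. Then $|\langle \rho_2(y_m)\rho_1(u_1^m)\zeta_k, \zeta_k\rangle| > 1/2$ for every $m$, which contradicts $\rho \in \mathcal W'_k$.

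Finally, by \eqref{eq-min} and Arveson's extension theorem, $\rho$ extends to a unital completely positive map $\Phi : \B(\rL^2(N)) \otimes_{\min} N_2 \to \B(H)$. Since $1 \otimes N_2$ lies in the multiplicative domain of $\Phi$, we have $\Phi(\B(\rL^2(N)) \otimes 1) \subset \rho_2(N_2)' = M$. If $\rE : M \to \rho_1(N)$ is any conditional expectation, then $T \mapsto \rho_1^{-1}(\rE(\Phi(T \otimes 1)))$ is a conditional expectation from $\B(\rL^2(N))$ onto $N$, and so $N$ is injective.
\end{proof}

\subsection*{Proofs of Corollary \ref{corC} and Theorem \ref{thmD}}

\begin{proof}[Proof of Corollary \ref{corC}]
If at most one of the factors is diffuse, then commuting copies of $N_1, \dots, N_n$ always generate their spatial tensor product. This tensor product is of type ${\rm I}$ exactly when none of the factors is diffuse. If two of the factors, say $N_1$ and $N_2$, are diffuse, apply Theorem \ref{thmB} to $N_1$ and $N_2 \ovt \cdots \ovt N_n$ with $P = \B(\ell^2)$.
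\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD}]
Take $P = \B(K)$ and $\zeta = \psi_1^{1/2} \otimes \psi_2^{1/2} \otimes \delta_0$. Let $\mathcal O_1$ be the set of all $\rho \in \mathcal O$ such that $\omega_\zeta \circ \rho_i = \psi_i$ for $i \in \{1, 2\}$. It contains $\pi$. Its closure $\mathcal Y_1$ is a Polish space, and every $\rho \in \mathcal Y_1$ satisfies the same two identities.

We show that $\mathcal V(\omega, \varepsilon) \cap \mathcal Y_1$ is dense in $\mathcal Y_1$ for all $\omega \in P_\ast$ and $\varepsilon > 0$. Let $\rho \in \mathcal Y_1$. By Theorem \ref{thm-generic}, $\mathcal V(\omega, \varepsilon/2)$ is open and dense in $\mathcal Y$. So there are $v_n \in \mathcal U(P)$ such that $\pi^{v_n} \in \mathcal V(\omega, \varepsilon/2)$ and $\pi^{v_n} \to \rho$. Lemma \ref{lem-correction}, applied to $\xi_n = v_n\zeta$, gives unit vectors $\eta_n$ with marginals $\psi_1$ and $\psi_2$ such that $\|\eta_n - v_n\zeta\| \to 0$. Choose $w_n \in \mathcal U(P)$ such that $w_nv_n\zeta = \eta_n$ and $\|w_n - 1\| \to 0$. Then $\pi^{w_nv_n} \in \mathcal O_1$ and $\pi^{w_nv_n} \to \rho$. Moreover, $\pi^{w_nv_n} \in \mathcal V(\omega, \varepsilon)$ for $n$ large enough.

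By the Baire category theorem in $\mathcal Y_1$, there is $\rho \in \mathcal Y_1 \cap \mathcal G$. By \eqref{eq-min} and Theorem \ref{thm-generic}, $\rho$ extends to an irreducible representation of $N_1 \otimes_{\min} N_2$ on $K$. Therefore $\omega_\zeta \circ \rho$ is a pure state, and its marginals are $\psi_1$ and $\psi_2$.
\end{proof}

\bibliographystyle{plain}

\begin{thebibliography}{HMV16}

\bibitem[AAP86]{AAP86} {\sc C.A. Akemann, J. Anderson, G.K. Pedersen}, {\it Excising states of ${\rm C}^*$-algebras.} Canad. J. Math. {\bf 38} (1986), 1239--1260.

\bibitem[Co76]{Co76} {\sc A. Connes}, {\it Classification of injective factors.} Ann. of Math. {\bf 104} (1976), 73--115.

\bibitem[Di77]{Di77} {\sc J. Dixmier}, {\it ${\rm C}^*$-algebras.} North-Holland, Amsterdam, 1977.

\bibitem[Gl61]{Gl61} {\sc J. Glimm}, {\it Type ${\rm I}$ ${\rm C}^*$-algebras.} Ann. of Math. {\bf 73} (1961), 572--612.

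\bibitem[Ha75]{Ha75} {\sc U. Haagerup}, {\it The standard form of von Neumann algebras.} Math. Scand. {\bf 37} (1975), 271--283.

\bibitem[HS90]{HS90} {\sc U. Haagerup, E. St\o rmer}, {\it Equivalence of normal states on von Neumann algebras and the flow of weights.} Adv. Math. {\bf 83} (1990), 180--262.

\bibitem[HI17]{HI17} {\sc C. Houdayer, Y. Isono}, {\it Factoriality, Connes' type ${\rm III}$ invariants and fullness of amalgamated free product von Neumann algebras.} {\tt arXiv:1712.01747}

\bibitem[HMV16]{HMV16} {\sc C. Houdayer, A. Marrakchi, P. Verraedt}, {\it Fullness and Connes' $\tau$ invariant of type ${\rm III}$ tensor product factors.} {\tt arXiv:1611.07914}

\bibitem[HU15]{HU15} {\sc C. Houdayer, Y. Ueda}, {\it Asymptotic structure of free product von Neumann algebras.} Math. Proc. Cambridge Philos. Soc. {\bf 161} (2016), 489--516.

\bibitem[Ke95]{Ke95} {\sc A.S. Kechris}, {\it Classical descriptive set theory.} Graduate Texts in Mathematics, {\bf 156}. Springer-Verlag, New York, 1995.

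\bibitem[KL97]{KL97} {\sc E. Knill, R. Laflamme}, {\it Theory of quantum error-correcting codes.} Phys. Rev. A {\bf 55} (1997), 900--911.

\bibitem[Lo87]{Lo87} {\sc R. Longo}, {\it Simple injective subfactors.} Adv. Math. {\bf 63} (1987), 152--171.

\bibitem[Ma75]{Ma75} {\sc O. Mar\'echal}, {\it Une remarque sur un th\'eor\`eme de Glimm.} Bull. Sci. Math. {\bf 99} (1975), 41--44.

\bibitem[MV23]{MV23} {\sc A. Marrakchi, S. Vaes}, {\it Ergodic states on type ${\rm III_1}$ factors and ergodic actions.} J. Reine Angew. Math. {\bf 809} (2024), 247--260.

\bibitem[MvN36]{MvN36} {\sc F.J. Murray, J. von Neumann}, {\it On rings of operators.} Ann. of Math. {\bf 37} (1936), 116--229.

\bibitem[Po81]{Po81} {\sc S. Popa}, {\it On a problem of R.V. Kadison on maximal abelian $\ast$-subalgebras in factors.} Invent. Math. {\bf 65} (1981), 269--281.

\bibitem[Po19]{Po19} {\sc S. Popa}, {\it On ergodic embeddings of factors.} {\tt arXiv:1910.06923}

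\bibitem[PV21]{PV21} {\sc S. Popa, S. Vaes}, {\it ${\rm W}^*$-rigidity paradigms for embeddings of ${\rm II_1}$ factors.} {\tt arXiv:2102.01664}

\bibitem[Ta03]{Ta03} {\sc M. Takesaki}, {\it Theory of operator algebras. ${\rm III}$.} Encyclopaedia of Mathematical Sciences, {\bf 127}. Springer-Verlag, Berlin, 2003.

\bibitem[To59]{To59} {\sc J. Tomiyama}, {\it On the projection of norm one in ${\rm W}^*$-algebras. ${\rm III}$.} T\^ohoku Math. J. {\bf 11} (1959), 125--129.

\end{thebibliography}

\end{document}
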